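\documentclass[12pt]{article}
\usepackage[margin=1.15in]{geometry}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Remark}[Theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathcal{H}^{n-1}}
\newcommand{\RR}{\mathcal{R}}

\begin{document}

\title{\textbf{On the smoothness of jump sets and free boundaries in optimal transport without convexity}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the set on which the optimal transport map for the quadratic cost is discontinuous. For smooth positive densities and any smoothly bounded target in $\R^n$, we prove that this set is a smooth hypersurface near $\HH$-almost every one of its points, and that the map is smooth up to it from both sides.

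We also prove that the free boundary in the Caffarelli--McCann partial transport problem is smooth outside a closed set of zero $\HH$ measure. Neither result assumes any convexity of the domains.
\end{abstract}

\section{Introduction}

Let $\Omega,\Omega^*\subset\R^n$, $n\ge2$, be bounded open sets, and let $f$ and $g$ be densities on $\Omega$ and $\Omega^*$ that lie between two positive constants. When their masses agree, Brenier's theorem \cite{B} gives a Lipschitz convex function $u\colon\R^n\to\R$ whose gradient is the optimal map for the quadratic cost:
\begin{equation}\label{eq:brenier}
(Du)_\#(f\chi_\Omega)=g\chi_{\Omega^*}.
\end{equation}
This is a weak form of $\det D^2u=f/g(Du)$. Caffarelli \cite{C92} showed that $u$ is smooth in $\Omega$ if the densities are smooth and $\Omega^*$ is convex, and that without convexity the map may tear $\Omega$ apart. It does so along the \emph{jump set}
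\[
J:=\{x\in\Omega:\; u\text{ is not differentiable at }x\}.
\]

Much is known about the size of the singularities. Figalli \cite{F10} in the plane and Figalli--Kim \cite{FK} in all dimensions proved that $u$ is smooth outside a closed null set, and De Philippis--Figalli \cite{DF} treated general costs. Recently, Chen--Li--Li--Liu--Wu \cite{CLLLW} showed that the singular set has Hausdorff dimension at most $n-1$.

Less is known about their regularity. As for any convex function, $J$ is covered by countably many graphs of differences of convex functions \cite{Z}. In the plane, Yu \cite{Y} and Figalli \cite{F10} obtained a $C^1$ structure. Kitagawa--McCann \cite{KM} proved $C^{1,\alpha}$ regularity of the tears between strictly convex components of the target, and Chen--Liu \cite{CL} proved smoothness when the target consists of two disjoint, smooth, uniformly convex domains. Polygonal and polyhedral targets are studied in \cite{CLL} and \cite{P}. To our knowledge, it was open whether the jump set of a general smooth target is smooth, even at almost every point. We prove that it is.

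Let us call $x_0\in J$ \emph{regular} if it has a neighborhood in which $J$ is a $C^\infty$ hypersurface and, on each side of this hypersurface, $u$ is $C^\infty$ up to $J$ with positive definite Hessian. The set $J_{reg}$ of regular points is relatively open in $J$.

\begin{Theorem}[Partial regularity of the jump set]\label{thm:jump}
Suppose that $\Omega^*$ has $C^\infty$ boundary, $f\in C^\infty(\Omega)$ and $g\in C^\infty(\overline{\Omega^*})$. If $u$ satisfies \eqref{eq:brenier}, then
\[
\HH(J\setminus J_{reg})=0 .
\]
\end{Theorem}

The same question arises in optimal partial transport. Here the masses of $f$ and $g$ may differ, and one fixes $0<m<\min\{\int f,\int g\}$. One then minimizes $\int|x-y|^2\,d\gamma$ among measures $\gamma$ of mass $m$ with marginals $f_m\le f$ and $g_m\le g$. Caffarelli--McCann \cite{CM} formulated this as a Monge-Amp\`ere obstacle problem. When the domains are separated by a hyperplane, $f_m=f\chi_U$ for an open active region $U$, and the free boundary
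\[
\mathcal F:=\Omega\cap\partial U
\]
lies on a Lipschitz graph. They proved that $\mathcal F$ is $C^{1,\alpha}$ for strictly convex domains; see Figalli \cite{Fp} and Indrei \cite{I} for overlapping domains. Chen--Liu--Wang \cite{CLW} obtained higher regularity for uniformly convex domains, and Chen--Li--Liu \cite{CLL} treated non-convex polygons.

\begin{Theorem}[Partial regularity of the free boundary]\label{thm:free}
Suppose that $\overline\Omega$ and $\overline{\Omega^*}$ are strictly separated by a hyperplane, $\Omega^*$ has $C^\infty$ boundary, $f\in C^\infty(\Omega)$ and $g\in C^\infty(\overline{\Omega^*})$. Then, outside a relatively closed set of zero $\HH$ measure, $\mathcal F$ is a $C^\infty$ hypersurface and the optimal map is $C^\infty$ up to $\mathcal F$.
\end{Theorem}

\begin{Remark}
An exceptional set is needed in Theorem \ref{thm:jump}: for constant densities on a ball and a concentric annulus, $J$ is a single point. We do not decide whether the exceptional sets have dimension at most $n-2$.
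\end{Remark}

Our starting point is the work of Jin--Tu--Xiong \cite{JTX} on the obstacle problem $\det D^2v=v^q\chi_{\{v>0\}}$. Extending an argument of Caffarelli \cite{C93}, they apply the volume bound for sections on the side of the free boundary where the equation is active. An upper bound on the growth of the solution away from the free boundary then limits the number of its flat directions. We use this mechanism on each side of $J$. Once $u$ is known to grow at most quadratically away from $J$, the volume bound leaves no flat direction at all, and a perturbation argument can begin.

The growth estimate requires the segment $\partial u(x)$ to meet $\partial\Omega^*$ transversally. In \cite{CLW,CL}, this obliqueness comes from convexity. We show that it holds almost everywhere on $J$ for every smooth target.

Section \ref{sec:trans} proves this transversality statement. Section \ref{sec:smooth} establishes quadratic growth and smoothness at transversal points, and ends with the proofs of Theorems \ref{thm:jump} and \ref{thm:free}.

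\section{Flat directions and transversality on the jump set}\label{sec:trans}

Until Section \ref{sec:proofs}, $u$ is a Lipschitz convex solution of \eqref{eq:brenier}, and smoothness of the data is assumed only where it is stated. We write $u^*$ for the Legendre transform of $u$, and refer to \cite{Fb} for the classical theory of Aleksandrov solutions. Since almost no slope is a subgradient at two points, \eqref{eq:brenier} gives
\begin{equation}\label{eq:mass}
\int_E f=\int_{\partial u(E)\cap\Omega^*}g\qquad\text{for Borel sets }E\subset\Omega .
\end{equation}
In particular, $\det D^2u\ge c>0$ in $\Omega$ in the Aleksandrov sense. We need three known facts.

\begin{Lemma}[Volume bound, see \cite{C93,JTX}]\label{lem:volume}
If $O\subset\Omega$ is convex, $\ell$ is affine and $0\le u-\ell\le h$ in $O$, then $|O|\le Ch^{n/2}$.
\end{Lemma}

Indeed, let $x_1+AB_1$ be the John ellipsoid of $O$. By convexity,
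\begin{equation}\label{eq:john}
|A^T(\eta-D\ell)|\le 2h\qquad\text{for }\eta\in\partial u(x_1+AB_{1/2}),
\end{equation}
and so \eqref{eq:mass} gives $|\det A|^2\le Ch^n$.

\begin{Lemma}[Figalli--Kim, Section 3 in \cite{FK}]\label{lem:FK}
If $x\in\Omega$ and $\partial u(x)\cap\Omega^*\ne\emptyset$, then $u$ is $C^1$ and strictly convex near $x$. It is $C^\infty$ near $x$ if $f$ is smooth near $x$ and $g$ is smooth near $Du(x)$.
\end{Lemma}

\begin{Lemma}[Mooney, Theorem 1.1 in \cite{M}]\label{lem:mooney}
For $\HH$-almost every $x\in\Omega$, some supporting plane of $u$ at $x$ touches the graph only at $x$.
\end{Lemma}

\subsection{Generic points of the jump set}

\begin{Definition}
A point $x\in J$ is generic if
\begin{itemize}
\item[(G1)] $\partial u(x)$ is a segment $[y^-,y^+]$;
\item[(G2)] for some $C$, we have $u(x+z)-u(x)-y^+\cdot z\le C|z|^2$ for all $z\perp(y^+-y^-)$;
\item[(G3)] every supporting plane of $u$ at $x$ touches the graph only at $x$.
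\end{itemize}
\end{Definition}

The set where $\dim\partial u\ge2$ has zero $\HH$ measure \cite{Z}, so (G1) holds almost everywhere on $J$. As in \cite{KM}, we describe $J$ by partial Legendre transforms. Fix a coordinate axis, say the last one, and rationals $t_0<t_1$. Let $J'$ consist of the points $x\in J$ satisfying (G1) for which the interval $I=\{y_n:y\in\partial u(x)\}$ contains $[t_0,t_1]$ in its interior. It suffices to study each of these countably many sets $J'$.

For $\xi\in\R^{n-1}$, put
\[
\phi_t(\xi)=\inf_{s\in\R}\big(u(\xi,s)-ts\big).
\]
This function is concave in $t$. When finite, it is convex and Lipschitz in $\xi$. If $x=(\xi,x_n)\in J'$ and $t\in I$, then $\phi_t(\xi)=u(x)-tx_n$, and $p\in\partial\phi_t(\xi)$ if and only if $(p,t)\in\partial u(x)$. Hence $J'$ lies on the Lipschitz graph $x_n=(\phi_{t_0}-\phi_{t_1})(\xi)/(t_1-t_0)$. We label its points by $\xi$ and write
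\[
\partial u(x)=\{(p(\xi,t),t):\;t\in I(\xi)\},\qquad p(\xi,t)=a(\xi)+t\,b(\xi).
\]

\begin{Lemma}\label{lem:generic}
$\HH$-almost every point of $J$ is generic.
\end{Lemma}

\begin{proof}
The function
\[
\tilde\phi_t(z')=\phi_t(\xi+z')-\phi_t(\xi)-p(\xi,t)\cdot z'
\]
is nonnegative and concave in $t\in I(\xi)$, so it is bounded by a multiple of $\tilde\phi_{t_0}(z')$. By Aleksandrov's theorem for $\phi_{t_0}$, for almost every $\xi$ there is $C$ such that
\begin{equation}\label{eq:c11}
0\le\tilde\phi_t(z')\le C|z'|^2\qquad\text{for all }z'\in\R^{n-1},\ t\in I(\xi).
\end{equation}
Since $t_0$ is interior to $I(\xi)$, we also have
\[
u(x+z)-u(x)-(p(\xi,t_0),t_0)\cdot z\ge c\,|z_n+b(\xi)\cdot z'|.
\]
The minimum of the left side in $z_n$ is $\tilde\phi_{t_0}(z')$. It is therefore attained within distance $C|z'|^2$ of $z_n=-b(\xi)\cdot z'$. As $u$ is Lipschitz, (G2) follows.

Now let $x$ satisfy (G1), (G2) and the conclusion of Lemma \ref{lem:mooney}. Suppose that a supporting plane $\ell$ at $x$ also touches the graph at $x+z$, where $z\ne0$ may be taken small. If $z\perp(y^+-y^-)$, then all supporting planes at $x$ touch at $x+z$, which is excluded. Otherwise, by (G2), $\{u\le\ell+h\}$ contains a cone with vertex $x+z$ over an $(n-1)$-dimensional ball of radius $c\sqrt h$. This cone has volume at least $ch^{(n-1)/2}$, which contradicts Lemma \ref{lem:volume} as $h\to0$.
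\end{proof}

\subsection{Separation from supporting planes}

We say that $u$ \emph{separates at a power rate} at $x$ if, for some $y\in\partial u(x)$, $c>0$ and integer $K$,
\begin{equation}\label{eq:power}
u(x+z)-u(x)-y\cdot z\ge c|z|^K\qquad\text{for }|z|\le1 .
\end{equation}
Taking convex combinations, the same then holds for every $y$ in the relative interior of $\partial u(x)$, with a different $c$.

\begin{Lemma}\label{lem:power}
If $\Omega^*$ has smooth boundary, then $u$ separates at a power rate at every generic point $x_0$.
\end{Lemma}

\begin{proof}
Consider the sections
\[
S(y,h)=\{x:\;u(x)+u^*(y)-x\cdot y\le h\}
\]
that contain $x_0$. By (G3) and compactness, they shrink to $x_0$ as $h\to0$, uniformly in $y$. Fix $h_0\le1$ such that they are compact subsets of $\Omega$ for $h\le h_0$. Let $W(S)$ denote the mean width of $S$, which is comparable to its diameter. We will find $K$ such that
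\[
\Phi=W(S)^K\,|S|\,h^{-n-1}
\]
is bounded on these sections. Each of them contains a ball of radius $ch$, so this gives $W(S)^K\le Ch$, and hence \eqref{eq:power}.

Given $h_*>0$, choose $S=S(y,h)$ with $h_*\le h\le h_0$ at which $\Phi$ is at least half of its supremum over this range of heights. It is enough to bound $\Phi$ at $S$ independently of $h_*$. Put $W=W(S)$, let $x_1+AB_1$ be the John ellipsoid of $S$, and set
\[
Y=\partial u(x_1+AB_{1/2})\cap\Omega^* .
\]
By \eqref{eq:mass} and \eqref{eq:john}, $|Y|\ge c|S|$, the set $Y$ lies in a slab of width $Ch/W$, and $S\subset S(\eta,C_1h)$ for all $\eta\in Y$, with $C_1=C_1(n)$.

We can cover $\Omega^*$ by finitely many subsets $\Omega^*_i$ such that $\Omega_i^*+\mathcal C_i\subset\Omega^*$, where $\mathcal C_i$ is an open cone truncated at a fixed radius $\rho_0$. Let $L$ be a large constant. If $(C_1+2)h>h_0$ or $W\le Lh/\rho_0$, then $\Phi$ is bounded at $S$. Suppose that neither holds.

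For $\eta\in Y$, the section $S'=S(\eta,(C_1+2)h)$ contains $S$. By the choice of $S$,
\[
|S'|\le C_2|S|,\qquad W(S')\le C_2^{1/K}W,\qquad C_2=2(C_1+2)^{n+1}.
\]
The first inequality gives $S'\subset x_1+C(n)AB_1$. If $K=K(n,L)$ is large, the second gives $S'\subset S+B_{W/L}$. Indeed, the difference of the support functions of $S'$ and $S$ is nonnegative, is $CW$-Lipschitz, and has average at most $(C_2^{1/K}-1)W$ on the sphere.

Let $|w|\le Lh/W$, put $\varphi(x)=u(x)+u^*(\eta)-x\cdot\eta$, and let $x$ minimize $\varphi(x)-w\cdot x$ over $S'$. Comparison with the nearest point of $S$ gives $\varphi(x)\le(C_1+1)h$. Thus $x$ is interior to $S'$, and $\eta+w\in\partial u(x)$. By \eqref{eq:mass},
\[
|\Omega^*\cap(Y+B_{Lh/W})|\le C|S|\le C|Y|,
\]
with $C$ independent of $L$.

On the other hand, $|Y\cap\Omega_i^*|\ge c|Y|$ for some $i$, and $\mathcal C_i$ contains a direction that makes a definite angle with the slab. Translating $Y\cap\Omega^*_i$ in this direction, we find $cL$ disjoint copies of it in $\Omega^*\cap(Y+B_{Lh/W})$. This is a contradiction for large $L$.
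\end{proof}

\subsection{Transversality almost everywhere}

\begin{Proposition}\label{prop:trans}
Let $M=\{P=0\}$ be compact, where $P\in C^\infty(\R^n)$ and $DP\ne0$ on $M$. For $\HH$-almost every $x\in J$ at which $u$ separates at a power rate, the segment $\partial u(x)$ is not tangent to $M$ at any of its points, endpoints included.
\end{Proposition}

\begin{proof}
We work on one set $J'$, and put
\[
F(\xi,t)=P(p(\xi,t),t),\qquad \nu(\xi,t)=D_{y'}P(p(\xi,t),t)\in\R^{n-1}.
\]
A tangency is a zero of $F(\xi,\cdot)$ in $I(\xi)$ of order at least two. Suppose the proposition fails. Then there is a compact set $E\subset\R^{n-1}$ of positive measure whose points are generic, have a tangency, and satisfy \eqref{eq:c11} and \eqref{eq:power} with uniform constants, the latter for $y=(p(\xi,t_0),t_0)$. We will freely pass to compact subsets of positive measure.

For $\xi,\zeta\in E$, consider the affine function
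\[
q(t)=(\zeta-\xi)\cdot\big(p(\zeta,t)-p(\xi,t)\big),\qquad t\in I(\xi)\cap I(\zeta).
\]
It equals $\tilde\phi_t(\zeta-\xi)+\tilde\phi_t^*\big(p(\zeta,t)-p(\xi,t)\big)$, and both terms are nonnegative. Hence
\begin{equation}\label{eq:coco}
|p(\zeta,t)-p(\xi,t)|^2\le Cq(t),\qquad q(t_0)\ge c|\zeta-\xi|^K .
\end{equation}
Using $t=t_0,t_1$, we see that $\Lambda=(a,b)$ is Lipschitz and injective on $E$. Extend it to a bounded Lipschitz map on $\R^{n-1}$. At a tangency we have $\partial_nP=-\nu\cdot b$, so $|\nu|\ge c$ there.

We record two estimates. First, if $[t-\rho,t+\rho]\subset I(\xi)\cap I(\zeta)$, then $q(t)\ge c\rho\max q$, because $q$ is affine and nonnegative. Thus
\begin{equation}\label{eq:lower}
q(t)\ge c\rho\,\big(|\Lambda(\zeta)-\Lambda(\xi)|^2+|\zeta-\xi|^K\big).
\end{equation}
Second, there is a small $r_0>0$ such that, if $t\in I(\xi)\cap I(\zeta)$ and $\zeta-\xi=r_1\nu(\xi,t)-r_2\nu(\zeta,t)$ with $0\le r_2\le r_1\le r_0$, then
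\begin{equation}\label{eq:upper}
q(t)\le Cr_1\big(|F(\xi,t)|+|F(\zeta,t)|\big).
\end{equation}
Indeed, by Taylor's formula and \eqref{eq:coco}, the scalar product of $p(\zeta,t)-p(\xi,t)$ with either $\nu(\xi,t)$ or $\nu(\zeta,t)$ is $F(\zeta,t)-F(\xi,t)+O(q(t))$. The error can be absorbed.

\medskip
\textbf{(i): The case of tangencies of order at least $K+2$, possibly infinite.}
Let $\delta>0$ be small. For each $\xi\in E$ there is $t\in\delta\mathbb Z$, within $2\delta$ of the tangency, such that
\[
[t-\delta,t+\delta]\subset I(\xi),\qquad |F(\xi,t)|\le C\delta^{K+2},\qquad|\nu(\xi,t)|\ge c .
\]
One value of $t$ works on a set $E_t\subset E$ with $|E_t|\ge c\delta$. For $0\le r\le r_0$ with $r_0$ small, the maps $\xi\mapsto\xi+r\nu(\xi,t)$ are uniformly bi-Lipschitz. Take $\lceil C/\delta\rceil$ equally spaced values of $r$, with $C$ large. The corresponding images of $E_t$ lie in a fixed ball, so two of them meet. We obtain $\xi,\zeta\in E_t$ with
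\[
\zeta-\xi=r_1\nu(\xi,t)-r_2\nu(\zeta,t),\qquad r_1-r_2\ge c\delta .
\]
Since $\nu$ is Lipschitz, $|\zeta-\xi|\ge c\delta$. Now \eqref{eq:lower} and \eqref{eq:upper} give $\delta^{K+1}\le C\delta^{K+2}$, which fails for small $\delta$.

\medskip
We may therefore assume that each $\xi\in E$ has a tangency $\tau(\xi)$ of the same finite order $k\ge2$. Regard $\partial_t^{k-1}F=0$ as an equation in $(a,b,t)$. By the implicit function theorem and a countable covering, we may assume that $\tau=T\circ\Lambda$, where $T$ is bounded and $N$-Lipschitz for some $N\ge1$. We may also assume that either $\tau(\xi)$ stays at a fixed positive distance from the ends of $I(\xi)$, or it is always the upper end. The lower end is reduced to the upper one by a reflection.

We will use the following observation. If $X$ ranges over vector fields with bounded $C^{0,1}$ norms, then, uniformly in $X$,
\begin{equation}\label{eq:return}
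|\{\xi\in E:\;\xi+rX(\xi)\notin E\}|\le C\,|(E+B_{Cr})\setminus E|\to0\qquad\text{as }r\to0 .
\end{equation}

\textbf{(ii): The case of an interior tangency, or of $k\ge3$.}
For small $r>0$, define
\[
\lambda(\xi)=\big|\Lambda\big(\xi+r\nu(\xi,\tau(\xi))\big)-\Lambda(\xi)\big|,\qquad
t=\tau(\xi)-4N\lambda(\xi),\qquad \zeta=\xi+r\nu(\xi,t).
\]
By \eqref{eq:return}, we can choose $\xi\in E$ such that $\zeta\in E$. Write $\lambda=\lambda(\xi)$, so that $\lambda\le Cr$ and $\zeta\ne\xi$. The point $\zeta$ is within $Cr\lambda$ of $\xi+r\nu(\xi,\tau(\xi))$. Hence
\[
\lambda/2\le|\Lambda(\zeta)-\Lambda(\xi)|\le2\lambda,
\]
and $\lambda>0$ by injectivity. Both $\tau(\xi)$ and $\tau(\zeta)$ then lie in $[t+2N\lambda,t+6N\lambda]$, and \eqref{eq:upper} gives $q(t)\le Cr\lambda^k$. But \eqref{eq:lower} gives $q(t)\ge c\lambda^2$ for an interior tangency, and $q(t)\ge c\lambda^3$ for a tangency at the upper end. Either bound is a contradiction for small $r$.

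\medskip
\textbf{(iii): The case of $k=2$ at the upper end.}
Replacing $P$ by $-P$ if necessary, assume that $\partial_t^2F(\xi,\tau(\xi))<0$ on $E$. By \eqref{eq:return} and Fubini's theorem, there is $\xi_0\in E$ such that $E$ has upper linear density one at $\xi_0$ along the ray of direction $\nu(\xi_0,\tau(\xi_0))$. Translate the corresponding point of $J'$ to the origin, subtract an affine function from $u$, apply a shear $x_n\mapsto x_n+b(\xi_0)\cdot\xi$, rotate in $\xi$, and multiply $P$ by a positive constant. We may then assume that $u\ge u(0)=0$, $\tau(0)=0$, $p(0,\cdot)\equiv0$, and
\begin{equation}\label{eq:taylor}
P(y)=y_1-\kappa y_n^2+O(|y'||y|+|y_n|^3),\qquad\kappa>0 .
\end{equation}
Now $t_0<0$, and the closed set $A=\{s\ge0:se_1\in E\}$ has upper density one at $0$.

For small $s\in A$, put $\tau_s=\tau(se_1)$ and $\ell_s(t)=e_1\cdot p(se_1,t)$. By \eqref{eq:coco},
\begin{equation}\label{eq:line}
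|p(se_1,t)|^2\le Cs\,\ell_s(t)\qquad\text{for }t_0\le t\le\min\{0,\tau_s\}.
\end{equation}
We claim that $\tau_s<0$ when $s>0$. If not, \eqref{eq:taylor} and \eqref{eq:line} give $F(se_1,0)=(1+O(s))\ell_s(0)$ with $\ell_s(0)\ge0$. But $F(se_1,0)\le0$, since $F(se_1,\cdot)$ is concave near $0$ and has a double zero at $\tau_s$. Thus $p(se_1,0)=0$, contrary to (G3).

Consequently, \eqref{eq:line} applies at $t=\tau_s$. As $s\to0$, the equation $F=0$ gives $\ell_s(\tau_s)=(\kappa+o(1))\tau_s^2$ and $|p(se_1,\tau_s)|=o(|\tau_s|)$. Since $b(se_1)\to0$, the equation $\partial_tF=0$ then shows that $\ell_s$ has slope $(2\kappa+o(1))\tau_s$. Therefore,
\begin{equation}\label{eq:ell}
\ell_s(0)=-(\kappa+o(1))\tau_s^2,\qquad \ell_s(t_0)=(2\kappa+o(1))\,t_0\tau_s .
\end{equation}
So $\beta(s)=\ell_s(t_0)^2$ is comparable to $\tau_s^2$. It is nondecreasing on $A$ by the convexity of $\phi_{t_0}$.

Let $x(s)$ be the point of $J'$ labelled by $se_1$, and put $G(s)=u(x(s))\ge0$. For $s<s'$ in $A$, the affine function
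\[
\mu(t)=\frac{G(s')-G(s)-t\,(x_n(s')-x_n(s))}{s'-s}
\]
is a difference quotient of $\phi_t$ when $t_0\le t\le t_*:=\min\{\tau_s,\tau_{s'}\}$. Hence $\ell_s\le\mu\le\ell_{s'}$ on $[t_0,t_*]$. Letting the two points merge, we find that the derivative of $G$ along $A$ is $\ell_s(0)\le-c\beta(s)$ at every accumulation point. For an arbitrary pair, $|t_*|\le C|\tau_{s'}|$ and $\mu(t_0)\ge0$, so
\[
\frac{G(s')-G(s)}{s'-s}=\mu(0)\le2\mu(t_*)\le 2\ell_{s'}(t_*)\le C\beta(s').
\]

Extend $G$ affinely across each gap of $A$, and extend $\beta$ by its value at the right end of the gap. Then $G$ is Lipschitz, and near $0$ we have
\[
G'\le\beta H'\quad\text{a.e.},\qquad H(s)=C\,|[0,s]\setminus A|-c\,|[0,s]\cap A| .
\]
By the density of $A$, there are arbitrarily small $r$ with $H(r)<0$. Let $s_1$ be the first minimum point of $H$ on $[0,r]$. Then $s_1\in A$, $s_1>0$, and $\int_s^{s_1}H'<0$ for all $0\le s<s_1$. Since $\beta$ is positive and nondecreasing on $(0,s_1]$, the layer cake formula gives
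\[
G(s_1)\le\int_0^{s_1}\beta H'<0 .
\]
This contradicts $G\ge0$.
\end{proof}

\section{Quadratic growth and smoothness at transversal points}\label{sec:smooth}

Let $x_0$ be generic, with $\partial u(x_0)=[y_0^-,y_0^+]$, and let $f$ be smooth near $x_0$. We call $y_0^+$ a \emph{transversal end} if, near $y_0^+$, the set $\Omega^*$ is one side of a smooth hypersurface that meets the segment transversally at $y_0^+$, and $g$ is smooth up to this hypersurface. The same definition applies to $y_0^-$. By Lemma \ref{lem:FK}, the segment arrives at such an end from outside $\Omega^*$.

\subsection{Quadratic growth}

The upper bound below comes from a barrier for the linearized equation, in the spirit of Urbas \cite{U}. The lower bound is the volume argument of \cite{JTX}.

\begin{Proposition}\label{prop:growth}
If $y_0^+$ is a transversal end, then
\begin{align*}
u(x_0+z)-u(x_0)-y_0^+\cdot z&\le C|z|^2\qquad\text{whenever }(y_0^+-y_0^-)\cdot z\ge0,\\
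u(x_0+z)-u(x_0)-y_0^+\cdot z&\ge c|z|^2\qquad\text{for all small }z .
\end{align*}
\end{Proposition}

\begin{proof}
After an affine change of variables and the subtraction of an affine function, we have $x_0=y_0^+=0$, $y_0^-=-e_n$, $u(0)=0$, and $\Omega^*=\{y_n>\psi(y')\}$ near $0$, with $|\psi(y')|\le C|y'|^2$. Thus $u\ge\max\{0,-x_n\}$. By (G2), $u(x',0)\le C|x'|^2$, so $u^*(y)\ge c|y'|^2$. Fix $C_0$ such that $\psi(y')\le C_0u^*(y)$ for small $y$.

On the compact set $\{(x,y):|x|\le\rho,\ y\in\partial u(x)\}$, define
\[
\omega=y_n-C_0\big(x\cdot y-u(x)\big)=y_n-C_0u^*(y),\qquad \sigma=x_n+2u(x)\ge u(x).
\]
For small $\rho$, the slopes $y$ are close to $[-e_n,0]$. Hence, wherever $\omega>0$, the slope $y$ is close to $0$ and lies in $\Omega^*$. By Lemma \ref{lem:FK}, $u$ is smooth near such points. There we use the operator
\[
\mathcal L=u^{ij}\partial_{ij}+(\log g)_j(Du)\,\partial_j,
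\]
where $(u^{ij})=(D^2u)^{-1}$. Differentiating the equation gives $\mathcal Lu_k=(\log f)_k$, and therefore $|\mathcal L\omega|+|\mathcal L\sigma|\le C_1$ for some $C_1\ge1$. Moreover, $D\omega=D^2u\,(e_n-C_0x)$, so that
\[
u^{ij}\omega_i\sigma_j=(e_n-C_0x)\cdot(e_n+2Du)\ge\tfrac12 .
\]

Put $N=4C_1$ and $\Psi=e^{N\omega}-1-N'\sigma$. By (G3), we can choose $N'>Ne^N$ so large that $\Psi\le0$ when $|x|=\rho$. At a positive maximum of $\Psi$ we would have $0<\omega\le1$ and $Ne^{N\omega}D\omega=N'D\sigma$. It would follow that
\[
0\ge\mathcal L\Psi\ge-C_1Ne^N+\tfrac12NN'-C_1N'>0 .
\]
Hence $\Psi\le0$, and so $\omega\le N'\sigma$.

At $x=te_n$ with $t>0$, both $u(x)$ and $u^*(y)$ are at most $ty_n$. Thus
\[
y_n\le N't+(C_0+2N')\,ty_n,
\]
which gives $u(te_n)\le Ct^2$ for small $t$. Since $u$ is Lipschitz, this holds for all $t>0$. Together with (G2) and convexity, it proves the upper bound.

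Now take a small $z\neq0$ and put $h=u(z)>0$. The set $\{u\le h\}$ contains $z$ and a half ball of radius $c\sqrt h$ centered at $0$. By Lemma \ref{lem:volume},
\[
c\,|z|\,h^{\frac{n-1}2}\le Ch^{\frac n2},
\]
which is the lower bound.
\end{proof}

\subsection{Smoothness}

\begin{Proposition}\label{prop:smooth}
Suppose that $y_0^+$ is a transversal end and that one of the following holds:
\begin{itemize}
\item[(a)] $y_0^-$ is a transversal end, and the open segment $(y_0^-,y_0^+)$ does not meet $\overline{\Omega^*}$;
\item[(b)] $y_0^-=x_0$, $u\ge|x|^2/2$ near $x_0$ with equality at $x_0$, and $Du(x)\to y_0^+$ as $x\to x_0$ through the points of differentiability in $\{u>|x|^2/2\}$.
\end{itemize}
Then $x_0\in J_{reg}$.
\end{Proposition}

The boundary $\varepsilon$-regularity theorems of Chen--Figalli \cite{CF} and Miura--Otto \cite{MO} assume regularity of both boundaries, which is not yet available for $J$. We use Caffarelli's iteration \cite{C90} and, as in \cite{CF}, an even reflection. We run the iteration on both sides at once, since the two sides together control the flatness of $J$.

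Fix a small $\rho$, and set
\[
u^+(x)=\max\big\{x\cdot y-u^*(y):\;y\in\overline{\Omega^*}\cap\overline{B_\rho(y_0^+)}\big\}\le u(x).
\]
In case (a), define $u^-$ in the same way. In case (b), put $u^-=|x|^2/2$. At $x_0$ the only maximizer for $u^+$ is $y_0^+$. Hence the maximizers, and all subgradients of $u^+$, tend to $y_0^+$ as $x\to x_0$. Since $Du\in\Omega^*$ almost everywhere, in both cases $u=\max\{u^+,u^-\}$ near $x_0$.

From now on we work in a small neighborhood of $x_0$. There, $\Gamma=\{u^+=u^-\}$ is a Lipschitz graph contained in $J$, and it separates the open sets $\Omega^\pm=\{u^\pm>u^\mp\}$. We claim that
\begin{equation}\label{eq:side}
\partial u^+(x)\cap\Omega^*\ne\emptyset\quad\Longrightarrow\quad x\in\Omega^+ .
\end{equation}
Indeed, let $y$ lie in this intersection. Then $(u^+)^*=u^*$ near $y$, so $y\in\partial u(x)$ and $u^+(x)=u(x)$. Lemma \ref{lem:FK} excludes $x\in\Gamma$.

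For $x\in\Gamma$, choose maximizers $y^\pm$, with $y^-=x$ in case (b). By \eqref{eq:side}, $y^+\in\partial\Omega^*$. Let $\nu$ be the inner unit normal at $y^+$, and put
\[
e=\frac{y^+-y^-}{|y^+-y^-|},\qquad\theta=\frac{f(x)}{g(y^+)},\qquad
\varphi_r^\pm(z)=\frac{u^\pm(x+rz)-u(x)-ry^\pm\cdot z}{r^2}\ge0 .
\]
By transversality, $e\cdot\nu\ge c$. We use the oblique reflection and projection
\[
\RR z=z-2\,\frac{e\cdot z}{e\cdot\nu}\,\nu,\qquad \pi z=z-\frac{\min\{e\cdot z,0\}}{e\cdot\nu}\,\nu .
\]
We state the estimates for the side $+$. In case (a) they are always applied to both sides, each with its own $e$, $\nu$ and $\theta$. In case (b), $\varphi_r^-=|z|^2/2$ needs no estimate.

\begin{Lemma}\label{lem:approx}
There is $c_0>0$ with the following property. Suppose that $\varphi_r^+,\varphi_r^-\le N$ in $B_1$, and that $r$ is small depending on $N$. Then there is an $\RR$-invariant convex Aleksandrov solution $w$ of $\det D^2w=\theta$, defined on an $\RR$-invariant ellipsoid containing $B_{c_0}$, such that
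\[
|\varphi_r^+-w\circ\pi|\le C(N)\,r^{1/n}\qquad\text{in }B_{c_0}.
\]
The constants do not depend on $x\in\Gamma$.
\end{Lemma}

\begin{proof}
Write $\varphi=\varphi_r^+$. The rescaled set $\Omega^+$ is
\[
\Omega_r^+=\{z:\;(y^+-y^-)\cdot z>r(\varphi_r^--\varphi_r^+)(z)\},
\]
so its boundary in $B_1$ lies in $\{|e\cdot z|\le Cr\}$. After a volume preserving linear map of bounded distortion, we may assume that $e=\nu=e_n$. We work in a fixed small ball $B_{2c}$, on which $|D\varphi|\le C$. In this range of slopes $\eta$, the boundary of the rescaled target $\Omega_r^*$ lies in $\{|\eta_n|\le Cr\}$.

Let $\delta=Cr$ with $C$ large. Wherever $u^+$ is differentiable, its gradient is a maximizer. It therefore lies in $\overline{\Omega^*}$, and by \eqref{eq:side} it lies in $\partial\Omega^*$ at points outside $\Omega^+$. Taking limits and convex hulls, all $\eta\in\partial\varphi(z)$ satisfy
\begin{equation}\label{eq:neumann}
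\eta_n\ge-\delta,\qquad\text{and}\qquad |\eta_n|\le\delta\quad\text{if }z_n<-\delta/2 .
\end{equation}
Hence $|\partial\varphi(B_{2c})\setminus\Omega_r^*|\le Cr$. Also, \eqref{eq:mass} and \eqref{eq:side} give, for Borel sets $E\subset B_{2c}$,
\[
|\partial\varphi(E)\cap\Omega_r^*|=(\theta+O(r))\,|E\cap\Omega_r^+| .
\]

By \eqref{eq:neumann}, the function
\[
\hat\varphi(z)=\varphi(z',|z_n|-\delta)+\delta|z_n|
\]
is convex and even in $z_n$, and $|\varphi-\hat\varphi\circ\pi|\le Cr$ in $B_c$. Its subgradients on $\{z_n=0\}$ satisfy $|\eta_n|\le2\delta$, so this hyperplane carries Monge-Amp\`ere mass at most $Cr$. Altogether, the measure $\mu=|\det D^2\hat\varphi-\theta\,dz|$ has mass at most $Cr$ in $B_c$.

Let $w$ solve $\det D^2w=\theta$ in $B_c$ with $w=\hat\varphi$ on $\partial B_c$. It is even by uniqueness. Let $\zeta$ solve $\det D^2\zeta=\mu$ with zero boundary values. By superadditivity of the Monge-Amp\`ere measure and the comparison principle, $\hat\varphi+\zeta\le w$ and $w+\zeta\le\hat\varphi$. Aleksandrov's maximum principle gives $|\zeta|\le Cr^{1/n}$, and the lemma follows.
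\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:smooth}]
Call a convex quadratic polynomial $Q$ \emph{admissible} at $x\in\Gamma$ if $Q\circ\RR=Q$ and $\det D^2Q=\theta$. Put $\alpha=\frac1{2n}$.

\medskip
\textbf{Step 1: The first scale.}
Take $x=x_0$. In the coordinates of the proof of Proposition \ref{prop:growth}, the upper bound there gives
\[
u^*(y)\ge c\,\big(|y'|^2+\max\{y_n,0\}^2\big).
\]
So $u^*(y)\ge c|y|^2$ on $\overline{\Omega^*}$ near $0$. Hence $\varphi_r^+\le C|z|^2$, and likewise $\varphi_r^-\le C|z|^2$. The lower bound in Proposition \ref{prop:growth} gives $\varphi_r^+\ge c|z|^2$ in $B_1\cap\{e\cdot z\ge Cr\}$.

By Lemma \ref{lem:approx}, along a sequence $r\to0$ the functions $\varphi_r^+$ converge uniformly near $0$ to $w\circ\pi$. Here $w$ is an $\RR$-invariant solution of $\det D^2w=\theta$ with $c|z|^2\le w\le C|z|^2$. Its small sections at $0$ are compact, so $w$ is smooth near $0$. Let $Q$ be its second order Taylor polynomial, and choose $\Lambda$ with $2\Lambda^{-1}I<D^2Q<\frac12\Lambda I$. For every $\varepsilon_0>0$, there are then arbitrarily small $r_0$ such that $|\varphi_{r_0}^+-Q\circ\pi|\le\varepsilon_0/2$ in $B_1$. In case (a), we take the same $r_0$ on both sides.

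Fix such an $r_0$. All the data are continuous as $x\to x_0$ in $\Gamma$. Thus, for every $x\in\Gamma$ close to $x_0$, a multiple $Q_0$ of $Q+Q\circ\RR$ is admissible at $x$, obeys the same Hessian bounds, and satisfies $|\varphi_{r_0}^+-Q_0\circ\pi|\le\varepsilon_0$ in $B_1$.

\medskip
\textbf{Step 2: Iteration.}
Fix such a point $x$. For a small $s>0$, put $r_j=s^jr_0$ and $\varepsilon_j=s^{j\alpha}\varepsilon_0$. We construct admissible polynomials $Q_j$ with
\begin{equation}\label{eq:induct}
\Lambda^{-1}I\le D^2Q_j\le\Lambda I,\qquad|\varphi_{r_j}^+-Q_j\circ\pi|\le\varepsilon_j\quad\text{in }B_1 .
\end{equation}
Suppose that \eqref{eq:induct} holds up to $j$. Since $\varphi_{r_j}^+\ge0=\varphi_{r_j}^+(0)$ and $Q_j$ is invariant, its lower order coefficients are bounded. Hence $\varphi_{r_j}^\pm\le N(\Lambda)$ in $B_1$. Lemma \ref{lem:approx} gives a solution $w$ with
\[
|w-Q_j|\le\varepsilon_j+Cr_j^{1/n}\le2\varepsilon_j
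\]
on a fixed half ball, provided that $r_0$ is small. By invariance, the same holds on a fixed ball. If $\varepsilon_0$ is small, the interior estimates of Pogorelov and Calabi apply to $w$. Schauder estimates for the linear equation satisfied by $w-Q_j$ then give $\|w-Q_j\|_{C^3}\le C\varepsilon_j$ on a smaller fixed ball.

Let $Q'$ be the second order Taylor polynomial of $w$ at $0$. It is admissible, and
\[
|\varphi_{r_j}^+-Q'\circ\pi|\le C\varepsilon_js^3+Cr_j^{1/n}\quad\text{in }B_s,\qquad|D^2Q'-D^2Q_j|\le C\varepsilon_j .
\]
Choose $s$ with $Cs^3\le\frac12s^{2+\alpha}$, then $\varepsilon_0$ with $C\sum\varepsilon_j\le\Lambda^{-1}$, and then $r_0$ with $Cr_0^{1/n}\le\frac12\varepsilon_0s^{2+\alpha}$. With these choices, $Q_{j+1}(z)=s^{-2}Q'(sz)$ satisfies \eqref{eq:induct}.

The polynomials $r_j^2Q_j(z/r_j)$ converge to an admissible polynomial $Q_x$ such that
\begin{equation}\label{eq:expansion}
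|u^+(x+z)-u(x)-y^+\cdot z-Q_x(\pi z)|\le C|z|^{2+\alpha}\qquad\text{for }|z|\le r_0,
\end{equation}
with $C$ independent of $x$. As $\varphi_r^+\ge0=\varphi_r^+(0)$, the polynomial $Q_x$ is a quadratic form.

\medskip
\textbf{Step 3: $C^{2,\alpha}$ regularity up to $\Gamma$.}
By the quadratic bounds on both sides, $\Gamma-x\subset\{|e\cdot z|\le C|z|^2\}$ near $0$, for each $x\in\Gamma$. Thus $\Gamma$ is $C^{1,1}$, and we may replace $\pi z$ by $z$ in \eqref{eq:expansion} when $x+z\in\overline{\Omega^+}$.

A point of $\Omega^+$ at a small distance $d$ from $\Gamma$ has the form $x+de$ with $x\in\Gamma$. On $B_1(e)$ we have $|\varphi_d^+-Q_x|\le Cd^\alpha$, so on $B_{1/2}(e)$ the subgradients of $\varphi_d^+$ are within $Cd^{\alpha/2}$ of $DQ_x$. By invariance,
\[
\nu\cdot DQ_x(z)=\frac{e\cdot z}{e\cdot\nu}\,D^2Q_x(\nu,\nu)\ge c\qquad\text{in }B_{1/2}(e).
\]
Hence the corresponding subgradients of $u$ lie in $\Omega^*$, and $u$ is smooth in $\Omega^+$. Caffarelli's interior estimates \cite{C90,Fb} bound $\varphi_d^+$ in $C^{2,\alpha}(B_{1/3}(e))$. In particular, $\det D^2\varphi_d^+-\theta$ is $O(d)$ in $C^1$ there. Schauder estimates for the difference now give
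\[
\|\varphi_d^+-Q_x\|_{C^{2,\alpha}(B_{1/4}(e))}\le Cd^\alpha .
\]
Also, \eqref{eq:expansion} at two points $x,\tilde x\in\Gamma$ implies $|D^2Q_x-D^2Q_{\tilde x}|\le C|x-\tilde x|^\alpha$. Together, these show that $u\in C^{2,\alpha}(\overline{\Omega^\pm})$ with positive definite Hessian. In particular, $J=\Gamma$ near $x_0$.

\medskip
\textbf{Step 4: Higher regularity.}
The map $Du^+$ sends $\Omega^+$ into $\Omega^*$ and $\Gamma$ into $\partial\Omega^*$. It is therefore a diffeomorphism from a neighborhood of $x_0$ in $\overline{\Omega^+}$ onto a neighborhood of $y_0^+$ in $\overline{\Omega^*}$.

Suppose that $u\in C^{k,\alpha}(\overline{\Omega^\pm})$ for some $k\ge2$. Then $\Gamma$, whose normal is parallel to $Du^+-Du^-$, has a $C^{k,\alpha}$ defining function $\varrho$. Near $y_0^+$, the function $u^*$ is $C^{k,\alpha}$ in $\overline{\Omega^*}$ and solves
\[
\det D^2u^*=\frac{g}{f(Du^*)}\quad\text{in }\Omega^*,\qquad \varrho(Du^*)=0\quad\text{on }\partial\Omega^* .
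\]
The boundary is smooth, and the boundary condition is oblique because $e\cdot\nu>0$. After flattening the boundary, tangential difference quotients of $u^*$ solve linear oblique problems with $C^{k-2,\alpha}$ interior coefficients and $C^{k-1,\alpha}$ boundary coefficients. Schauder estimates \cite[Section 6.7]{GT} and the equation give $u^*\in C^{k+1,\alpha}$, and hence $u\in C^{k+1,\alpha}(\overline{\Omega^\pm})$. The proposition follows by induction.
\end{proof}

\subsection{Proofs of Theorems \ref{thm:jump} and \ref{thm:free}}\label{sec:proofs}

\begin{proof}[Proof of Theorem \ref{thm:jump}]
By Lemmas \ref{lem:generic} and \ref{lem:power} and Proposition \ref{prop:trans}, almost every $x_0\in J$ is generic and the segment $\partial u(x_0)$ is nowhere tangent to $\partial\Omega^*$. By Lemma \ref{lem:FK}, this segment does not meet $\Omega^*$. Its relative interior then avoids $\partial\Omega^*$ as well, since a contact there would be tangential. Its endpoints are limits of gradients of $u$, so they lie on $\partial\Omega^*$. Thus both are transversal ends, and Proposition \ref{prop:smooth}(a) applies.
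\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:free}]
We first recall how the problem reduces to \eqref{eq:brenier}. By the duality in \cite[Section 2]{CM}, there are a constant $\lambda$ and a function $v\in C(\overline{\Omega^*})$ with $v\ge|y|^2/2-\lambda$ such that, setting
\[
\bar u(x)=\max_{y\in\overline{\Omega^*}}\big(x\cdot y-v(y)\big),\qquad u=\max\{\bar u,\,|x|^2/2\},
\]
the following hold for the optimal plan $\gamma$:
\begin{itemize}
\item $u(x)+v(y)=x\cdot y$ almost everywhere for $\gamma$;
\item $u=|x|^2/2$ almost everywhere for $f-f_m$;
\item $v=|y|^2/2-\lambda$ almost everywhere for $g-g_m$.
\end{itemize}
To make $u$ Lipschitz, we continue $|x|^2/2$ as a Lipschitz convex function outside a ball containing both domains.

By the separation, $\bar u-|x|^2/2$ increases at a definite rate in a fixed direction in $\Omega$. Hence
\[
U=\Omega\cap\{\bar u>|x|^2/2\},\qquad\mathcal F=\Omega\cap\{\bar u=|x|^2/2\}\subset J .
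\]
Put $V=\Omega^*\cap\{v>|y|^2/2-\lambda\}$. For $g_m$-almost every $y$ we have $v(y)=u^*(y)$ and $Du^*(y)\in\Omega$. On the other hand, $Du^*(y)=y\notin\Omega$ almost everywhere on $\Omega^*\cap\{u^*=|y|^2/2-\lambda\}$. So $g_m=g\chi_V$, and
\[
(Du)_\#(f\chi_\Omega)=g\chi_V+f\chi_{\Omega\setminus\overline U}.
\]
This is \eqref{eq:brenier} with the open target $V\cup(\Omega\setminus\overline U)$.

At each $x\in\mathcal F$, the paraboloid $|x|^2/2$ touches $u$ from below, so \eqref{eq:power} holds with $K=2$. By Lemma \ref{lem:generic} and Proposition \ref{prop:trans}, almost every $x_0\in\mathcal F$ is generic and $\partial u(x_0)$ is nowhere tangent to $\partial\Omega^*$. By the separation, this segment is $[x_0,y_0]$, where $y_0\in\overline{\Omega^*}$ is a maximizer for $\bar u(x_0)$.

We claim that $V$ coincides with $\Omega^*$ near this segment. For $y\in\overline{\Omega^*}$,
\[
v(y)-|y|^2/2+\lambda\ \ge\ \lambda-|y-x_0|^2/2,
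\]
with equality at $y_0$. In particular, $2\lambda\ge|y_0-x_0|^2$. Note also that $u\le|x|^2/2+\lambda$ on both domains. If $2\lambda=|y_0-x_0|^2$, this would give
\[
u(y_0)\le|y_0|^2/2+\lambda=u(x_0)+y_0\cdot(y_0-x_0),
\]
contrary to (G3). So the segment lies in the open ball $B_{\sqrt{2\lambda}}(x_0)$, within which $V$ and $\Omega^*$ coincide. This proves the claim.

By Lemma \ref{lem:FK} and the absence of tangencies, the segment meets $\overline{\Omega^*}$ only at $y_0$, which is a transversal end. At points of differentiability in $U$ we have $Du\in\overline{\Omega^*}$, so $Du\to y_0$ as these points tend to $x_0$. Proposition \ref{prop:smooth}(b) now applies, with $\Omega^+=U$ and $\Gamma=\mathcal F$ near $x_0$. The points at which the conclusion of the theorem holds form a relatively open subset of $\mathcal F$, and we have shown that it has full $\HH$ measure.
\end{proof}

\end{document}
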